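\documentclass[11pt]{article}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\jy}{\langle y\rangle}
\title{\bfseries Isolated singularities of solutions to the Yamabe equation:\\ the optimal regularity of the metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how much regularity of the background metric the Caffarelli--Gidas--Spruck theorem requires in dimensions $7\le n\le29$. If the metric lies in the little H\"older class of order $(n-2)/4$, an isolated singularity of a positive solution of the Yamabe equation is removable or of Fowler type. This fails in the ordinary H\"older class of the same order. Below that order, every strict supersolution is the asymptotic profile of a solution. We also find, in all dimensions $n\ge7$, the exact H\"older exponent up to which a metric that is not locally conformally flat can be approximated by metrics of smaller constant positive scalar curvature.
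\end{abstract}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix $n\ge7$ and a Riemannian metric $g$ on the unit ball $B_1\subset\R^n$. Put
\[
p=\frac{n+2}{n-2},\qquad K=n(n-2),\qquad c(n)=\frac{n-2}{4(n-1)},\qquad L_g=\Delta_g-c(n)\Scal_g .
\]
The metric $u^{4/(n-2)}g$ has scalar curvature $4n(n-1)$ exactly when
\begin{equation}\label{eq:Y}
-L_gu=Ku^p,\qquad u>0 .
\end{equation}
This equation has a weak meaning as soon as $g$ and $u$ are $C^1$. A singularity at the origin is \emph{removable} if $u$ extends to a positive $C^1$ solution. A \emph{Fowler solution} $u_F$ is a radial solution of the flat equation on $\R^n\setminus\{0\}$ that is singular at $0$. For such a solution, $|x|^{(n-2)/2}u_F$ is a positive periodic, possibly constant, function of $\log|x|$.

For the flat metric, Caffarelli--Gidas--Spruck \cite{CGS} showed that a nonremovable singularity is asymptotic to a Fowler solution; see also \cite{KMPS}. For smooth curved metrics this was proved by Marques \cite{Ma} when $n\le5$, by Xiong--Zhang \cite{XZ} when $n=6$, and by Han--Xiong--Zhang \cite{HXZ} under a flatness or growth condition. Han, Jiang, Wang, Xiong and Zhang \cite{I} then proved it for all smooth metrics when $n\le29$, and they gave counterexamples for $n\ge30$ in \cite{II}.

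The estimates in \cite{I} use more than $n+3$ derivatives of the metric. We ask how many are needed, and what replaces the classification when there are too few. The answer is governed by
\[
\alpha=\frac{n-2}{4}.
\]
For $\beta=k+\theta$ with $k\in\mathbb N$ and $0<\theta\le1$, write $\cC^\beta=C^{k,\theta}$, and let $\fc^\beta$ be the closure of $C^\infty$ in $\cC^\beta$. For an integer $\beta$ this gives $\cC^\beta=C^{\beta-1,1}$ and $\fc^\beta=C^\beta$. Let $W_g$ denote the Weyl tensor.

\begin{theorem}\label{thm:main}
Suppose that either
\begin{enumerate}[label=\textup{(\Alph*)}]
\item $7\le n\le29$ and $g\in\fc^{\alpha}(B_1)$, or
\item $n\ge10$, $g\in C^2(B_1)$ and $W_g(0)\neq0$.
\end{enumerate}
Let $u$ solve \eqref{eq:Y} in $B_1\setminus\{0\}$. Then the singularity is removable, or, in coordinates with $g_{ij}(0)=\delta_{ij}$,
\[
u(x)=u_F(|x|)\bigl(1+O(|x|^\theta)\bigr)\qquad\text{as }x\to0
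\]
for a Fowler solution $u_F$ and some $\theta>0$.
\end{theorem}

The hypothesis in (A) cannot be weakened, and below it no classification remains.

\begin{theorem}\label{thm:failure}
Let $n\ge7$ and $1<\beta<\alpha$. Let $w$ be any smooth positive function on $B_1\setminus\{0\}$ with $-\Delta w>Kw^p$. There are a metric $g\in\cC^\beta(B_1)$, smooth away from $0$, and a smooth solution $u\ge w/2$ of \eqref{eq:Y} in $B_1\setminus\{0\}$ such that, for every $N$,
\[
\int_{B_r}|u-w|\,dx=O(r^N),\qquad \limsup_{x\to0}|x|^Nu(x)=\infty .
\]
If $w$ is bounded, one can take $g\in\cC^\alpha(B_1)$.
\end{theorem}

For example, in dimension $10$ the classification holds for $C^2$ metrics and fails for $C^{1,1}$ metrics. In dimension $26$ it holds for $C^6$ and fails for $C^{5,1}$. Theorem~\ref{thm:failure} applies to $w=a|x|^{-\gamma}$ for every $0<\gamma\le\frac{n-2}2$ and small $a>0$. It also applies to $w=a|x|^{-(n-2)/2}\psi(x/|x|)$ with $\psi$ close to $1$ in $C^2$. The latter choice gives complete ends that are not asymptotically radial, even on average.

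The same exponent decides whether constant scalar curvature survives in a weak limit. Let $(M,g_0)$ be a smooth closed connected manifold with $\Scal_{g_0}>4n(n-1)$. Call $g_0$ \emph{$\beta$-approximable} if there are smooth metrics $g_k\to g_0$ in $\cC^\beta$ and smooth positive functions $u_k\to1$ in $L^1$ such that each $u_k^{4/(n-2)}g_k$ has scalar curvature exactly $4n(n-1)$.

\begin{theorem}\label{thm:closed}
Let $n\ge7$ and $\beta>1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $g_0$ is not locally conformally flat, it is $\beta$-approximable if and only if $\beta<\min\{2,\alpha\}$.
\item If $g_0$ is locally conformally flat and $n\le29$, it is $\beta$-approximable if and only if $\beta<\alpha$.
\end{enumerate}
\end{theorem}

The rigid halves of these statements rest on two estimates. The first is uniform in the metric and the solution.

\begin{theorem}\label{thm:upper}
Let $g_k\to g$ in $\fc^\beta(\overline{B_1})$. Assume that either $7\le n\le29$ and $\beta=\alpha$, or $n\ge10$, $\beta=2$ and $W_g$ has no zeros. Let $\Lambda=\emptyset$ or $\Lambda=\{0\}$, and put $d_\Lambda=\min\{1,\dist(\cdot,\Lambda)\}$. If $u_k\ge c_0>0$ solves \eqref{eq:Y} for $g_k$ in $B_1\setminus\Lambda$, then
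\[
u_k\le C\,d_\Lambda^{-(n-2)/2}\quad\text{in }B_{1/2}\setminus\Lambda ,
\]
with $C$ independent of $k$.
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $n\ge7$ and $g\in\fc^\alpha(B_1)$, or assume \textup{(B)}. If a solution of \eqref{eq:Y} satisfies $u\le C|x|^{-(n-2)/2}$ near a nonremovable singularity at $0$, then $u\ge c|x|^{-(n-2)/2}$ near $0$ for some $c>0$.
\end{theorem}

Blow-up for metrics of finite regularity goes back to Ambrosetti--Malchiodi \cite{AM} and Berti--Malchiodi \cite{BM}. The latter obtain noncompactness for $C^k$ metrics when $n\ge4k+3$, which is the condition $k<\alpha$. Smooth examples are due to Brendle \cite{Br} and Brendle--Marques \cite{BrM}, and examples with an unbounded number of bubbles to Gong--Li \cite{GL}. For the flat equation with a variable coefficient, the effect of the regularity of that coefficient on singularities was studied in \cite{CL,Ta,TZ}. Lohkamp's $h$-principle \cite{Lo} lowers scalar curvature by $C^0$-small changes of the metric, and Wan \cite{Wa} does so with bounded first derivatives. That mechanism stops at one derivative, since scalar curvature is weakly continuous under $C^1$ convergence. In Theorem~\ref{thm:closed} the conformal structures converge in a stronger topology, and the curvature is lost in a cloud of bubbles.

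We do not treat $n\le6$. For $n\ge30$ and locally conformally flat $g_0$, we prove approximability for $\beta<\alpha$ and leave the exact threshold open.

\subsection*{Overview of the proofs}

\noindent\textbf{Notation.} We write $\nu=\frac{n-2}{2}=2\alpha$, $\jy=(1+|y|^2)^{1/2}$ and $Du=\nu u+y\cdot\nabla u$. The symbols $\lesssim$ and $\asymp$ hide constants that do not depend on the sequence index. A \emph{bubble} is a translated and rescaled copy of $U=\jy^{2-n}$. Fix a radial cutoff $0\le\chi\le1$ with $\chi=1$ on $B_1$ and $\supp\chi\subset B_2$, and put $\chi_r=\chi(\cdot/r)$. Let $\cV_m$ be the space of trace free symmetric matrices $H$ of homogeneous polynomials of degree $m$ with $H(y)y=0$. Put $\cV_{\le\beta}=\bigoplus_{2\le m\le\beta}\cV_m$.

\subsection*{Part I: Overview of the rigidity}

A bubble of scale $\eps$ on a positive background has interaction energy at least $c\eps^\nu$. A perturbation of the metric of size $\tau$ at that scale changes its energy only by $O(\tau^2)$, because the round sphere is Einstein. The Taylor polynomial of the metric contributes with a favorable sign. The remainder has $\tau=o(\eps^\alpha)$, so $\tau^2=o(\eps^\nu)$, and no balance is possible.

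Three ingredients come from \cite{I}: the positivity of two quadratic forms, the use of the sign of the nonlinearity to neutralize other bubbles, and the recursion of Pohozaev invariants along necks, which develops \cite{CL,Ma,HXZ}. In place of the corrected profiles of \cite{I} we use one compactness statement, Lemma~\ref{lem:exp}, which needs only one derivative of the metric and a bound on its scalar curvature. For the upper bound we replace the solution, outside a fixed rescaled ball, by the minimal solution beneath it.

\subsection*{Part II: Overview of the flexibility}

We replace the source $-\Delta w-Kw^p$ by a fine lattice of bubbles with the same mass distribution, in the spirit of \cite{CM}. Each bubble is held in place by its own perturbation of the metric, of amplitude $\eps^\alpha$ and width $\eps$. The amplitude and position of this perturbation supply the $n+1$ parameters needed to balance the bubble. The local solutions are joined by Corvino's deformation method.

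\subsection*{Organization of the rest of the paper}

Section~\ref{sec:prelim} contains the normal form and the expansion lemma. Sections~\ref{sec:upper} and~\ref{sec:lower} prove Theorems~\ref{thm:upper}, \ref{thm:lower} and~\ref{thm:main}. Section~\ref{sec:ball} constructs the lattice of bubbles in a ball. Section~\ref{sec:global} proves Theorems~\ref{thm:failure} and~\ref{thm:closed}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Metrics of finite regularity}

In coordinates,
\begin{equation}\label{eq:weakR}
\Scal_g=\partial_iA^i+B,
\end{equation}
where $A^i$ is linear and $B$ is quadratic in $\partial g$, with coefficients depending smoothly on $g$. This defines $L_g$ weakly for $g\in C^1$. By approximation, conformal covariance holds for $C^1$ factors.

Let $1<\beta<2$ and $g\in\fc^\beta$. On a small ball, $-L_g$ is coercive. By \cite[Theorem 8.34]{GT}, the solution of $L_g\kappa=0$ with boundary value $1$ lies in $\cC^\beta$ and depends continuously on $g$. It is therefore a positive function in $\fc^\beta$, and $\kappa^{4/(n-2)}g$ is scalar flat. In local arguments with $\beta<2$ we always make this change first. Thus $\Scal_g$ is always a bounded function, and solutions lie in $W^{2,q}_{\rm loc}$, where we fix $q=2n$.

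For $g=\exp h$ put
\[
N_g(x)=|h|+|x||\nabla h|+|x|^2|\Scal_g| .
\]

\begin{lemma}\label{lem:normal}
Let $\beta>1$. Let $g$ range over a compact set of metrics in $\fc^\beta$, scalar flat if $\beta<2$, and let $x_0$ range over a compact set of interior points. After smooth changes of coordinates and conformal factor, with uniform bounds, $x_0=0$ and $g=\exp(H+k)$ near $0$, where $H=\sum_mH^{(m)}\in\cV_{\le\beta}$ is uniformly bounded and
\begin{equation}\label{eq:rem}
|k|+|x||\nabla k|+|x|^2|\Scal_g-\Scal_{\exp H}|=o(|x|^\beta)
\end{equation}
uniformly. If $\beta\ge2$, then $|H^{(2)}|\asymp|W_g(x_0)|$.
\end{lemma}

\begin{proof}
If $\beta<2$, remove the first derivatives of $g$ at $x_0$ by a quadratic change of coordinates, and take $H=0$. If $\beta\ge2$, apply the conformal normal coordinates of \cite[Theorem 5.1]{LP} to the Taylor polynomial of $g$ of degree $\lfloor\beta\rfloor$. The difference between $g$ and this polynomial has derivatives of order $j\le2$ that are uniformly $o(|x|^{\beta-j})$. This property is preserved by the changes, and it gives \eqref{eq:rem}.
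\end{proof}

In this gauge $N_g=O(|x|^{\min\{\beta,2\}})$. On a small ball, $-L_g$ satisfies the maximum principle and the Harnack inequality. Its Dirichlet Green function is at most $C|x-y|^{2-n}$, and at least $c|x-y|^{2-n}$ in the ball of half the radius. The comparison principle also holds for nonnegative supersolutions with one puncture, as one sees by adding a small multiple of the Green function with pole there.

\subsection{Two quadratic forms}

Let $V$ be a bubble. Its \emph{Jacobi fields} are the derivatives of the bubble family at $V$. They include $DV$, and they span the kernel of $-\Delta-pKV^{p-1}$ in $\dot H^1(\R^n)$ \cite{BE}. Choose a basis $Z_0,\dots,Z_n$; for $V=U$ take $Z_0=DU$ and $Z_a=\partial_aU$. Fix a nonzero radial cutoff $\chi_*\ge0$ supported in $\{1<|y|<2\}$, and put
\[
\Theta_a=\chi_*Z_a,\qquad \ell(\phi)=\Bigl(\int\Theta_a\phi\Bigr)_{0\le a\le n}.
\]
The matrix $\int\Theta_aZ_b$ is invertible. We shall use the following fact:
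\begin{equation}\label{eq:kernel}
\begin{gathered}
-\Delta\phi-pKV^{p-1}\phi=\textstyle\sum c_a\Theta_a\ \text{ in }\R^n\setminus\{0\},\quad |\phi|\lesssim|y|^{-\nu},\quad \ell(\phi)=0\\
\text{together imply}\quad \phi=0,\ c=0 .
\end{gathered}
\end{equation}
Indeed, $\phi$ is the Newtonian potential of $pKV^{p-1}\phi+\sum c_a\Theta_a$. Iterating this gives $|\phi|\lesssim\jy^{2-n}$. Testing against the Jacobi fields gives $c=0$, and then $\phi$ is a Jacobi field with $\ell(\phi)=0$.

For a smooth symmetric matrix $H$, write $L_{\exp sH}=\Delta+sL^1+s^2L^2+O(s^3)$. If $H$ has compact support, then
\begin{equation}\label{eq:cancel}
\int Z\,L^1V=0\qquad\text{for every Jacobi field }Z .
\end{equation}
To see this, note that $V^{4/(n-2)}\delta$ is Einstein. Hence the action
\[
\int\Bigl(\tfrac12|\nabla u|_g^2+\tfrac12c(n)\Scal_gu^2-\tfrac K{p+1}u^{p+1}\Bigr)dV_g
\]
is stationary in $g$ at $(\delta,V)$ for every bubble $V$. Differentiating along the bubble family gives \eqref{eq:cancel}. By a cutoff, \eqref{eq:cancel} extends to polynomials $H$ of degree less than $\nu$.

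For $H$ of either kind, let $\psi$ be the solution of
\begin{equation}\label{eq:psi}
-\Delta\psi-pKV^{p-1}\psi=L^1V,\qquad |\psi|\lesssim|y|^{-\nu},\qquad \ell(\psi)=0 .
\end{equation}
It exists by \eqref{eq:cancel} and is unique by \eqref{eq:kernel}. Define
\begin{align*}
\cF(H,Z)&=-\int Z\Bigl(L^2V+L^1\psi+\tfrac12p(p-1)KV^{p-2}\psi^2\Bigr),\\
\cG(H)&=-\int\bigl(DV\,L^2V+DV\,L^1\psi+D\psi\,L^1V\bigr).
\end{align*}

\begin{proposition}[\cite{KMS,I}]\label{prop:pos}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $V=U$. The form $H\mapsto\cF(H,DU)$ is positive definite on $\cV_{\le\alpha}$ if $n\le29$, and on $\cV_2$ for all $n\ge7$.
\item For every bubble $V$ and every integer $2\le m<\nu$, the form $\cG$ is positive definite on $\cV_m$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The correction of Khuri--Marques--Schoen \cite{KMS} contains no spherical harmonics of degree $0$ or $1$, so it is the solution of \eqref{eq:psi}. Hence $\cF(H,DU)/c(n)$ is their Pohozaev form $I^{(n)}_\eps$, with the powers of $\eps$ absorbed into $H$; see the expansion preceding \cite[Lemma A.5]{I}. This form is positive definite on $\cV_{\le\nu}$ for $n\le24$ \cite[Proposition A.4]{KMS}, and on $\cV_{\le6}$ for $25\le n\le29$ \cite[Proposition A.2]{I}. Since $\alpha<7$ for $n\le29$, the first claim follows.

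An element of $\cV_2$ is divergence free and has $\psi=0$. Thus
\[
\cF(H,DU)=-\frac{c(n)}4\int|\nabla H|^2U\,DU=\frac{c(n)}2\int|\nabla H|^2U^2 .
\]

(ii) The number $\cG(H)$ is the coefficient of $s^2$ in $\int Dv_s\,(\Delta-L_{\exp sH})v_s$, where $v_s=V+s\psi$. It does not change when a Jacobi field is added to $\psi$, because $\int DV\,L^1V=0$ for all bubbles. By \cite[Lemma 7.3 and Proposition 6.9]{I}, it equals $2^{3-n}m$ times the spherical form that is shown to be positive definite on $\cV_m$ in \cite[Proposition 6.7]{I}.
\end{proof}

\subsection{The expansion near a bubble}

Let $0\le\beta<\nu$, and let $\tau_k\to0$, $\sigma_k\to0$ and $R_k\to\infty$. Put
\[
\Omega_k=\{\sigma_k/8<|y|<8R_k\},\qquad \zeta_k=\chi_{R_k}-\chi_{\sigma_k}.
\]
We allow $\sigma_k=0$, in which case $\Omega_k$ is a ball and $\zeta_k=\chi_{R_k}$. Let $\eta_0>0$ be a small dimensional constant. Suppose that $g_k=\exp h_k$ and $v_k$ satisfy, in $\Omega_k$,
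\begin{equation}\label{eq:hyp}
\begin{gathered}
N_{g_k}\le\min\{\eta_0,\,C\tau_k\jy^\beta\},\qquad 0<v_k\le C\jy^{2-n},\\
-L_{g_k}v_k=Kv_k^p+f_k+\textstyle\sum_ac_{k,a}\Theta_a .
\end{gathered}
\end{equation}
Here $f_k\to0$ uniformly, the $f_k$ are supported in a fixed ball, and $v_k$ converges to a bubble $V$ locally uniformly in $\R^n\setminus\{0\}$.

By the inverse function theorem there are bubbles $V_k\to V$ such that $\phi_k=v_k-V_k$ has $\ell(\phi_k)=0$. Let $Z^k\to Z$ be Jacobi fields of $V_k$. Define
\begin{gather*}
\|\phi_k\|=\sup_{\sigma_k\le r\le R_k}r^\nu\|\phi_k(r\,\cdot)\|_{W^{2,q}(B_2\setminus B_1)},\qquad
\mathcal N_k=v_k^p-V_k^p-pV_k^{p-1}\phi_k,\\
X_k=-\int\zeta_kZ^k\bigl((L_{g_k}-\Delta)v_k+K\mathcal N_k\bigr),\qquad
J_k=\int\zeta_k\,Dv_k\,(L_{g_k}-\Delta)v_k .
\end{gather*}
Multiplying the equation by $\zeta_kZ^k$ and integrating by parts gives
\begin{equation}\label{eq:force}
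\int\zeta_kZ^k\Bigl(f_k+\sum_ac_{k,a}\Theta_a\Bigr)=X_k-\int\phi_k\bigl(2\nabla\zeta_k\cdot\nabla Z^k+Z^k\Delta\zeta_k\bigr).
\end{equation}

\begin{lemma}\label{lem:exp}
Put $e_k=\sigma_k^{2\nu}+R_k^{\beta-2\nu}$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\|\phi_k\|+|c_k|\lesssim\tau_k+\|f_k\|_\infty+\sigma_k^\nu+R_k^{-\nu}$.
\item $|X_k|\lesssim(\tau_k+\|\phi_k\|)^2+\tau_ke_k$ and $|J_k|\lesssim\tau_k(\tau_k+\|\phi_k\|+e_k)$.
\item Let $H$ be a polynomial of degree less than $\nu$, or smooth with compact support. Suppose that $\sigma_k^\nu+R_k^{-\nu}=O(\tau_k)$ and $\|f_k\|_\infty=o(\tau_k)$. Suppose also that, locally in $\R^n\setminus\{0\}$, $h_k/\tau_k\to H$ in $C^1$ and $\Scal_{g_k}/\tau_k$ converges uniformly to the linearized scalar curvature of $H$. Then
\[
X_k/\tau_k^2\to\cF(H,Z),\qquad J_k/\tau_k^2\to-\cG(H).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have
\[
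(-L_{g_k}-P_k)\phi_k=(L_{g_k}-\Delta)V_k+f_k+\sum c_{k,a}\Theta_a ,
\]
where $0\le P_k\lesssim\jy^{-4}$ and $P_k\to pKV^{p-1}$ locally. Since $\beta<\nu$,
\[
|(L_{g_k}-\Delta)V_k|\lesssim\tau_k|y|^{-2}\jy^{\beta+2-n}\lesssim\tau_k|y|^{-\nu-2}.
\]
On $\partial\Omega_k$ we have $|y|^\nu|\phi_k|\lesssim\sigma_k^\nu+R_k^{-\nu}$.

Outside a fixed compact annulus, $(-L_{g_k}-P_k)|y|^{-\nu}\ge\frac12\nu^2|y|^{-\nu-2}$. By the maximum principle, $\sup|y|^\nu|\phi_k|$ is therefore controlled by the right side of (a), by $|c_k|$, and by the supremum of $|\phi_k|$ on that annulus. If the last two quantities were not controlled by the first, a normalized limit would contradict \eqref{eq:kernel}. Interior $W^{2,q}$ estimates on dyadic annuli complete the proof of (a).

(b) Consider first
\[
T_k=\int\zeta_kZ^k(L_{g_k}-\Delta)V_k .
\]
Insert \eqref{eq:weakR} and integrate the term $\partial_iA^i$ by parts. The integrand then involves only $h_k$ and $\nabla h_k$. Expand it in these variables.

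Apply \eqref{eq:cancel} to $\zeta_kh_k$; this is legitimate for $C^1$ tensors by approximation. It shows that the linear part reduces to an integral over $\supp\nabla\zeta_k$, which is $O(\tau_ke_k)$. The quadratic part and the remainder are bounded by $\tau_k^2\varrho$ and $N_{g_k}\tau_k^2\varrho$ respectively, up to constants, where
\[
\varrho=|y|^{-2}\jy^{2\beta+4-2n}\in L^1(\R^n).
\]
Hence $|T_k|\lesssim\tau_k^2+\tau_ke_k$.

Both $-X_k$ and $J_k$ equal $T_k$ plus terms containing $\phi_k$; for $J_k$ take $Z^k=DV_k$. On the annulus $\{r<|y|<2r\}$, the integrals of $|Z^k(L_{g_k}-\Delta)\phi_k|$ and of $|D\phi_k(L_{g_k}-\Delta)v_k|$ are at most
\[
C\tau_k\|\phi_k\|\min\{r^{\nu},r^{\beta-\nu}\}.
\]
These bounds are summable over dyadic $r$. Since $p\le2$, we also have
\[
|Z^k\mathcal N_k|\lesssim V_k^{p-1}\phi_k^2\lesssim\|\phi_k\|^2\jy^{-4}|y|^{2-n},
\]
which is integrable. This proves (b).

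(c) By (a), along a subsequence $c_k/\tau_k\to c$ and $\phi_k/\tau_k\to\psi$, weakly in $W^{2,q}_{\rm loc}$ and strongly in $C^1_{\rm loc}$ away from $0$. The limit solves \eqref{eq:psi} with the additional term $\sum c_a\Theta_a$. Testing against the Jacobi fields and using \eqref{eq:cancel} gives $c=0$. Moreover $e_k=o(\tau_k)$, and $N_{g_k}\to0$ pointwise. The summable bounds in (b) now allow us to pass to the limit term by term.
\end{proof}

\section{The critical upper bound}\label{sec:upper}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
\emph{Step 1. Rescaling.} Suppose that the estimate fails. By the usual selection of blow-up points and the Liouville theorem of \cite{CGS}, there are $x_k\in B_{3/4}$ and $\eps_k=o(d_\Lambda(x_k))$ such that the rescalings of $u_k$ about $x_k$ converge to $U$.

Use the gauge of Lemma~\ref{lem:normal} at $x_k$, on a ball of small fixed radius $\delta$, and rescale by $\eps_k$. We obtain metrics, again called $g_k$, and solutions $\hat v_k$ on $B_{8R_k}$, where $8R_k=\delta/\eps_k$. They satisfy
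\[
\hat v_k\to U\ \text{ in }C^1_{\rm loc}(\R^n),\qquad \hat v_k\ge c\eps_k^\nu .
\]
There may be one puncture, which tends to infinity. Let $H_k$ be the polynomial of Lemma~\ref{lem:normal}, and put
\[
\tilde H_k=H_k(\eps_k\,\cdot),\qquad \tau_k=|\tilde H_k|+\eps_k^\beta .
\]
The bound on $N_{g_k}$ in \eqref{eq:hyp} holds when $\delta$ is small.

\emph{Step 2. Removal of the other bubbles.} Let $G_k$ be the Dirichlet Green operator of $-L_{g_k}$ on $B_{8R_k}$. For a large fixed $A$, let $v_k$ be the minimal nonnegative solution of
\begin{equation}\label{eq:min}
v_k=KG_k\bigl(\chi_A\hat v_k^p+(1-\chi_A)v_k^p\bigr).
\end{equation}
For large $k$ we have $KG_k(\chi_A\hat v_k^p)\le C_0\jy^{2-n}$, with $C_0$ independent of $A$. Also
\begin{equation}\label{eq:tail}
\int_{|z|>A}|y-z|^{2-n}\langle z\rangle^{-n-2}\,dz\le CA^{-2}\jy^{2-n}.
\end{equation}
Thus, for large $A$, both $2C_0\jy^{2-n}$ and $\hat v_k$ are supersolutions of \eqref{eq:min}. Monotone iteration from $0$ gives a solution $v_k$ lying below both.

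Any limit of $v_k$ solves the same integral equation as $U$. By \eqref{eq:tail} that equation has only one solution below $2C_0\jy^{2-n}$ when $A$ is large. Hence $v_k\to U$ locally uniformly.

The difference $z_k=\hat v_k-v_k\ge0$ satisfies
\[
-L_{g_k}z_k=K(1-\chi_A)(\hat v_k^p-v_k^p)\ge0,
\]
and it is at least $c\eps_k^\nu$ on $\partial B_{8R_k}$. Therefore
\begin{equation}\label{eq:b}
b_k:=z_k(0)\ge c\eps_k^\nu,\qquad b_k\to0 .
\end{equation}
In $B_{4A}$, the function $z_k$ solves a linear equation whose potential is $O(A^{-4})$. The Harnack inequality and the gradient estimate give $z_k=b_k(1+O(|y|/A))$ in $B_{2A}$, with constants independent of $A$.

Consequently $v_k$ satisfies \eqref{eq:hyp} with $\sigma_k=0$, $c_k=0$ and
\[
f_k=K\chi_A(\hat v_k^p-v_k^p)=(1+o(1))\,pK\chi_AU^{p-1}z_k .
\]
Take $Z^k=DV_k$. Integration by parts gives $p\int U^{p-1}DU=-\nu\int U^p$. So, for $A$ fixed and large enough,
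\begin{equation}\label{eq:neg}
\int f_kZ^k=b_k\Bigl(-\nu K\int U^p+O(A^{-1})+o(1)\Bigr)\le-cb_k .
\end{equation}

\emph{Step 3. The balance.} By \eqref{eq:b}, $R_k^{-\nu}\lesssim b_k$. Lemma~\ref{lem:exp}(a) gives $\|\phi_k\|\lesssim\tau_k+b_k$. The last integral in \eqref{eq:force} is $O(R_k^{-2\nu})=O(b_k^2)$. Hence
\begin{equation}\label{eq:balance}
X_k\le-cb_k+O(b_k^2).
\end{equation}
Since $e_k\lesssim\eps_k^{2\nu-\beta}\le\tau_k$, Lemma~\ref{lem:exp}(b) shows that $b_k\lesssim(\tau_k+b_k)^2$. Therefore $b_k\lesssim\tau_k^2$.

Pass to a subsequence with $\tilde H_k/\tau_k\to H\in\cV_{\le\beta}$. By \eqref{eq:rem}, Lemma~\ref{lem:exp}(c) applies with this $H$. Dividing \eqref{eq:balance} by $\tau_k^2$ gives
\[
\cF(H,DU)\le-c\limsup b_k/\tau_k^2 .
\]
Proposition~\ref{prop:pos}(i) forces $H=0$ and $b_k=o(\tau_k^2)$. In other words,
\[
|\tilde H_k|=o(\eps_k^\beta),\qquad b_k=o(\eps_k^{2\beta}).
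\]
If $\beta=\alpha$, the second relation contradicts \eqref{eq:b}. If $\beta=2$ and $W_g$ has no zeros, the first contradicts $|\tilde H_k|\asymp\eps_k^2$.
\end{proof}

\section{The lower bound and Fowler asymptotics}\label{sec:lower}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Use Lemma~\ref{lem:normal} at the origin, with $\beta=\alpha$, or with $\beta=2$ in case (B). If $H\ne0$, let $m$ be its lowest degree. If $H=0$, put $m=\alpha$. In both cases $1<m\le\alpha$ and $N_g\lesssim|x|^m$.

\emph{Step 1. The profile.} Let $\vartheta(t)$ be the mean of $|x|^\nu u$ on the sphere $|x|=e^{-t}$. By the upper bound, $\vartheta$ is bounded, and the Harnack inequality holds on dyadic annuli.

The Green representation in a small ball $B_{e^{-t_0}}$ has no point mass, since $u=o(|x|^{2-n})$. Averaging it over spheres gives, for $t\ge t_0+1$,
\[
c\int_{t_0+1}^\infty e^{-\nu|t-s|}\vartheta(s)^p\,ds\le\vartheta(t)\le Ce^{-\nu(t-t_0)}+C\int_{t_0}^\infty e^{-\nu|t-s|}\vartheta(s)^p\,ds .
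\]
The upper estimate holds for all $t\ge t_0$.

Fix $\gamma<\nu$ with $p\gamma>\nu$. For small $\delta>0$, put $S=\{t_0\}\cup\{t\ge t_0:\vartheta(t)\ge\delta\}$. Off $S$ we have $\vartheta^p\le\delta^{p-1}\vartheta$. Iterating the upper estimate therefore gives $\vartheta\lesssim e^{-\gamma\dist(t,S)}$. Inserting this once more gives the exponent $\nu$. Together with the lower estimate and the Harnack inequality, we obtain
\begin{equation}\label{eq:profile}
\vartheta(t)\asymp e^{-\nu\dist(t,S)} .
\end{equation}
If $S$ is bounded, then $u$ is bounded and the singularity is removable. If $\dist(t,S)$ is bounded, the theorem holds. We may thus assume that $S$ is unbounded and has arbitrarily long gaps.

\emph{Step 2. The Pohozaev invariant on the gaps.} Put
\[
\cP(r)=\int\Bigl(Du\,\nabla u\cdot\nabla\chi_r-(x\cdot\nabla\chi_r)\bigl(\tfrac12|\nabla u|^2-\tfrac K{p+1}u^{p+1}\bigr)\Bigr).
\]
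The Pohozaev identity reads
\begin{equation}\label{eq:poh}
\cP(r)-\cP(r')=\int(\chi_r-\chi_{r'})\,Du\,(L_g-\Delta)u .
\end{equation}
For $r'<r$ the right side is $O(r^m)$, so $\cP$ has a limit at $0$.

Consider gaps of length $T\to\infty$, and let $r$ be the radius corresponding to the midpoint. By \eqref{eq:profile}, the functions $e^{\nu T/2}r^\nu u(r\,\cdot)$ subconverge to a harmonic function comparable to $1+|y|^{2-n}$. This limit is $a+b|y|^{2-n}$ with $a,b\asymp1$. On it, the quadratic part of $\cP$ equals $\nu(n-2)|S^{n-1}|ab$. Hence there is $T_0$ such that
\begin{equation}\label{eq:gap}
\cP(r)\asymp e^{-\nu T}\qquad\text{at the midpoint of each gap of length }T\ge T_0 .
\end{equation}
Call these gaps long. There are arbitrarily long gaps, so $\cP(r)\to0$. By \eqref{eq:gap}, the lengths of the long gaps then tend to infinity.

Let $\rho_1>\rho_2>\cdots$ be the radii at which the long gaps end. The functions $v_j=\rho_j^\nu u(\rho_j\,\cdot)$ subconverge to positive flat solutions on $\R^n\setminus\{0\}$ that are comparable to $|y|^{2-n}$ for $|y|\ge1$. By \cite{CGS}, each limit is a bubble, because a Fowler solution does not have this decay. A bubble is bounded near $0$, so the next long gap begins within a bounded distance of $-\log\rho_j$.

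Let $r_j\asymp(\rho_j\rho_{j+1})^{1/2}$ be the midpoint radius of that next gap. Put
\[
\mu_j=\cP(r_j),\qquad \sigma_j=r_j/\rho_j,\qquad R_j=r_{j-1}/\rho_j,\qquad \tau_j=\rho_j^m .
\]
Then $0<\mu_j\to0$, and
\begin{equation}\label{eq:mu}
\mu_j\asymp\sigma_j^{2\nu},\qquad \mu_{j-1}\asymp R_j^{-2\nu}\asymp(\rho_j/\rho_{j-1})^\nu .
\end{equation}
By \eqref{eq:profile}, $v_j\asymp\jy^{2-n}$ on $\Omega_j$. So \eqref{eq:hyp} holds with $\beta=m$, $f_j=0$ and $c_j=0$.

\emph{Step 3. The recursion.} Identity \eqref{eq:poh} says that $\mu_{j-1}-\mu_j=J_j$. Every subsequence has a further subsequence to which Lemma~\ref{lem:exp} applies. Parts (a) and (b) of that lemma and \eqref{eq:mu} therefore give
\[
|\mu_{j-1}-\mu_j|\lesssim\tau_j^2+\tau_j\bigl(\sqrt{\mu_j}+\sqrt{\mu_{j-1}}\bigr).
\]
The $\tau_j$ decrease at least geometrically. Summing, we find that $M_j=\sup_{i\ge j-1}\mu_i$ satisfies $M_j\lesssim\tau_j^2+\tau_j\sqrt{M_j}$. Hence
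\begin{equation}\label{eq:mubound}
\mu_{j-1}+\mu_j\lesssim\tau_j^2 .
\end{equation}

If $H=0$, then $\tau_j^2=\rho_j^\nu$. Now \eqref{eq:mu} and \eqref{eq:mubound} give $\rho_{j-1}^{-\nu}\lesssim1$, which is false.

If $H\ne0$, then \eqref{eq:mubound} allows us to apply Lemma~\ref{lem:exp}(c) with the limit $H^{(m)}$. By Proposition~\ref{prop:pos}(ii), every subsequential limit of $J_j/\tau_j^2$ is negative. So $\mu_j>\mu_{j-1}$ for all large $j$, which contradicts $0<\mu_j\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the comparison principle, $u$ has a positive lower bound near $0$. Apply Theorems~\ref{thm:upper} and~\ref{thm:lower} in a small ball. If the singularity is not removable, they give $u\asymp|x|^{-\nu}$.

Since $g\in\fc^{5/4}$, we may pass to the scalar flat gauge, with a $C^1$ factor equal to $1$ at the origin. In this gauge $-\Delta_gu=Ku^p$, and Schauder estimates give $u\in C^2$ with $|\nabla^ju|\lesssim|x|^{-\nu-j}$ for $j\le2$. Therefore
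\[
-\Delta u=K(1+O(|x|))u^p .
\]
The theorem of Taliaferro--Zhang \cite[Theorem 1]{TZ}, in the form used in \cite[Section 9.2]{I}, states the following. A $C^2$ function $u\asymp|x|^{-\nu}$ with $-\Delta u=K(1+O(|x|^\theta))u^p$ and $0<\theta<1$ equals $u_F(1+O(|x|^\theta))$ for some Fowler solution $u_F$. Returning to the original gauge multiplies $u$ by $1+O(|x|)$.
\end{proof}

\section{A lattice of bubbles in a ball}\label{sec:ball}

\begin{proposition}\label{prop:ball}
Let $\mathcal B\subset\R^n$ be a ball and let $w\in C^\infty(\overline{\mathcal B})$ be positive. Suppose that $f=-\Delta w-Kw^p$ is nonnegative, not identically zero, and compactly supported in $\mathcal B$. Suppose also that $-\Delta-pKw^{p-1}$ is positive definite on $H_0^1(\mathcal B)$. Then there are smooth metrics $g_\eps$ and smooth solutions $u_\eps$ of \eqref{eq:Y} in $\mathcal B$ such that, as $\eps\to0$:
\begin{enumerate}[label=\textup{(\roman*)}]
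\item $g_\eps=\delta$ outside an $o(1)$-neighborhood of $\supp f$, and $g_\eps\to\delta$ in $\cC^\beta$ for all $\beta<\alpha$;
\item $\|g_\eps-\delta\|_{\cC^\alpha}\le C(n)(\max w)^{1/2}$;
\item $u_\eps\to w$ in $L^1(\mathcal B)$ and smoothly on compact subsets of $\overline{\mathcal B}\setminus\supp f$;
\item $u_\eps\ge w-o(1)$ and $\max u_\eps\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1. The approximate solution.} Define the mesh $d$ by
\[
K\eps^\nu\int U^p=d^n\max f .
\]
Then $\sqrt\eps\asymp d^{n/(n-2)}=o(d)$. Choose points $x_i\in d\mathbb Z^n$, within $o(1)$ of $\supp f$, such that $d^n(\max f)\sum_i\delta_{x_i}$ converges weakly to $f\,dx$. To do so, select the appropriate fraction of lattice points in each cube of an intermediate mesh.

Put $U_i=\eps^{-\nu}U((x-x_i)/\eps)$. Let $\hat U$ equal $U_i$ on the cube of side $d$ centered at $x_i$, and $0$ outside these cubes. With $G$ the Dirichlet Green operator of $-\Delta$ on $\mathcal B$, define
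\[
\Phi=w+G\Bigl(K\sum_iU_i^p-f\Bigr),\qquad\text{so that}\qquad -\Delta\Phi=Kw^p+K\sum_iU_i^p .
\]
We have $KGU_i^p=U_i+O(\eps^\nu)$. Outside the cube of $x_i$,
\[
KGU_i^p=d^n(\max f)G(\cdot,x_i)+O(\eps^{\nu+2}|x-x_i|^{-n}).
\]
The terms with $d/2\le|x-x_i|\le\rho$ contribute $O(\rho^2)$ to the sum. The more distant terms are handled by the weak convergence. Hence, uniformly in $\mathcal B$,
\begin{equation}\label{eq:Phi}
\Phi=w+\hat U+o(1),\qquad \sum_iU_i\lesssim\Phi,\qquad G(\Phi^p)\lesssim\Phi .
\end{equation}
Since $1<p<2$, it follows that
\[
\Bigl|\Phi^p-w^p-\sum_iU_i^p\Bigr|+\bigl|\Phi^{p-1}-w^{p-1}-\hat U^{p-1}\bigr|\Phi\lesssim E+o(1),\qquad E:=\hat U+\hat U^{p-1}.
\]
Moreover,
\begin{equation}\label{eq:E}
GE=o(1)\,\Phi .
\end{equation}
Indeed, $E\lesssim\hat U^{p'}+\min\{1,\hat U\}^{p-1}$ with $p'=\frac{n+1}{n-2}$. The second term is bounded and tends to $0$ in measure, because $\sqrt\eps=o(d)$. For the first, $GU_i^{p'}\lesssim\eps^{\nu(p-p')}U_i$.

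\emph{Step 2. The linear problem.} Write $\phi^{(i)}(y)=\eps^\nu\phi(x_i+\eps y)$ for functions and $F^{[i]}(y)=\eps^{\nu+2}F(x_i+\eps y)$ for sources. Let $\Theta_{i,a}$ be the source with $\Theta_{i,a}^{[i]}=\Theta_a$, formed from $V=U$. Put
\[
\|\phi\|_*=\sup\frac{|\phi|}\Phi+\max_i\|\phi^{(i)}\|_{W^{2,q}(B_2)},\qquad
|F|_*=\sup\frac{G|F|}\Phi+\max_i\|F^{[i]}\|_{L^q(B_3)} .
\]
We claim that, for small $\eps$, the problem
\begin{equation}\label{eq:lin}
-\Delta\phi-pK\Phi^{p-1}\phi=F+\sum_{i,a}c_{i,a}\Theta_{i,a},\qquad \phi|_{\partial\mathcal B}=0,\qquad \ell(\phi^{(i)})=0\ \text{ for all }i,
\end{equation}
has a unique solution, and that $\|\phi\|_*+\max|c_{i,a}|\le C|F|_*$ with $C$ independent of $\eps$.

By the Fredholm alternative and interior estimates, it suffices to exclude a sequence with
\[
\sup|\phi|/\Phi+\max|c_{i,a}|=1,\qquad |F|_*\to0 .
\]
Rescale such a sequence about any choice of centers $x_i$. The limit is bounded by $U$ and satisfies \eqref{eq:kernel}, so it vanishes. Thus $\max|c_{i,a}|\to0$, and for each fixed $A$ we have $\phi=o(U_i)$ on $B_{A\eps}(x_i)$, uniformly in $i$. By \eqref{eq:tail} and \eqref{eq:E},
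\[
G(\hat U^{p-1}|\phi|)\lesssim(A^{-2}+o(1))\Phi .
\]
Letting $A\to\infty$ and using Step 1, we get $\phi-pKG(w^{p-1}\phi)=o(1)\Phi$. The Green function of $-\Delta-pKw^{p-1}$ is $O(|x-y|^{2-n})$, and this kernel maps $\Phi$ to $O(\Phi)$. Hence $\phi=o(1)\Phi$, a contradiction.

\emph{Step 3. The metric and the projected equation.} Let $\mathcal W$ be a nonzero algebraic Weyl tensor and $\kappa\in(0,\frac14)$. Define
\[
\mathfrak h_{ab}=C_\kappa\,\mathcal W_{acbe}\,\partial_c\partial_e\chi_\kappa ,
\]
with $C_\kappa$ chosen so that $\int|\nabla\mathfrak h|^2=1$. This tensor is symmetric, trace free and divergence free. It is supported in $B_{2\kappa}$, and $\|\mathfrak h\|_{L^2}\le C\kappa$.

Put $r_0=1/(2\sqrt n)$, and let $0<a_-<a_+$ be dimensional constants to be chosen. For parameters $a_i\in[a_-,a_+]$ and $\xi_i\in[-r_0,r_0]^n$, define
\[
g_\eps=\exp\Bigl(\eps^\alpha\sum_i\sqrt{a_iw(x_i)}\;\mathfrak h\Bigl(\frac{x-x_i}\eps-\xi_i\Bigr)\Bigr).
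\]
The summands have disjoint supports. Once $\kappa=\kappa(n)$ is fixed, (i) and (ii) follow by scaling.

We solve
\begin{equation}\label{eq:proj}
-L_{g_\eps}u=Ku^p+\sum_{i,a}c_{i,a}\Theta_{i,a},\qquad u=\Phi+\phi,
\end{equation}
with the side conditions in \eqref{eq:lin}. This is \eqref{eq:lin} with
\[
F=K\Bigl(\Phi^p-w^p-\sum_iU_i^p\Bigr)+K\bigl((\Phi+\phi)^p-\Phi^p-p\Phi^{p-1}\phi\bigr)+(L_{g_\eps}-\Delta)(\Phi+\phi).
\]
The first term is $o(1)$ in $|\cdot|_*$, by Step 1. For small $\|\phi\|_*$, the second is $O(\|\phi\|_*^2)$, with Lipschitz constant $O(\|\phi\|_*)$, by \eqref{eq:Phi}. The operator in the third is supported in the balls $B_{2\eps}(x_i)$, and it has norm $O(\eps^\alpha)$ from $\|\cdot\|_*$ to $|\cdot|_*$.

The contraction principle gives a solution of \eqref{eq:proj} that depends continuously on the parameters and satisfies
\begin{equation}\label{eq:close}
u=(1+o(1))(w+\hat U)
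\end{equation}
uniformly. It remains to choose the parameters so that all $c_{i,a}$ vanish.

\emph{Step 4. Balancing.} Take any sequence of indices $i$ and parameters, and pass to a subsequence along which $a_i$, $\xi_i$ and $w(x_i)$ converge. Apply Lemma~\ref{lem:exp} to $v=u^{(i)}$, with
\[
V=U,\qquad \beta=0,\qquad \sigma=0,\qquad R=\eps^{-1/2},\qquad \tau=\eps^\alpha=R^{-\nu}.
\]
Let $V_i$ be the adjusted bubble, and let $Z_b^i\to Z_b$ be its Jacobi fields. By \eqref{eq:close},
\[
v-V_i=\eps^\nu(w(x_i)+o(1))\qquad\text{for }R\le|y|\le2R .
\]
The integral of $2\nabla\chi_R\cdot\nabla Z_b^i+Z_b^i\Delta\chi_R$ is $-\int_{\partial B_R}\partial_rZ_b^i+o(1)$. This tends to $-\gamma_n\delta_{b0}$, where $\gamma_n=\nu(n-2)|S^{n-1}|$. So \eqref{eq:force} and Lemma~\ref{lem:exp}(c) give
\begin{equation}\label{eq:mult}
\frac1{\eps^\nu w(x_i)}\sum_ac_{i,a}\int\Theta_aZ_b^i=a_i\,\cF\bigl(\mathfrak h(\cdot-\xi_i),Z_b\bigr)+\gamma_n\delta_{b0}+o(1).
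\end{equation}
The sequence was arbitrary, so the error is uniform in $i$ and in all the parameters.

For a trace free and divergence free $H$, the expansion of the scalar curvature in \cite[Proposition 26]{Br} gives
\[
L^1v=-\operatorname{div}(H\nabla v),\qquad L^2v=\tfrac12\operatorname{div}(H^2\nabla v)+\tfrac{c(n)}4|\nabla H|^2v .
\]
For $H=\mathfrak h(\cdot-\xi)$, the source $L^1U$ is $O(\kappa)$ in $\dot H^{-1}$. Hence $\|\nabla\psi\|_{L^2}=O(\kappa)$ in \eqref{eq:psi}, and
\[
\cF\bigl(\mathfrak h(\cdot-\xi),Z_b\bigr)=-\tfrac{c(n)}4\,U(\xi)Z_b(\xi)+O(\kappa).
\]
On the cube $[-r_0,r_0]^n$, the function $UZ_0$ lies between two positive constants. For $b\ge1$, the function $-UZ_b$ is a positive multiple of $\xi^b$.

Choose $a_-$ small and $a_+$ large, then $\kappa$ small, and finally $\eps$ small. The component $b=0$ of \eqref{eq:mult} is then positive when $a_i=a_-$ and negative when $a_i=a_+$. The component $b\ge1$ has the sign $\pm$ when $\xi_i^b=\pm r_0$. These signs hold whatever the other parameters are.

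By the Poincar\'e--Miranda theorem, the left side of \eqref{eq:mult} vanishes for all $i$ and $b$ at some value of the parameters. The matrix $\int\Theta_aZ_b^i$ is invertible, so all $c_{i,a}$ vanish. The function $u$ is then a smooth solution. Properties (iii) and (iv) follow from \eqref{eq:close}, the limit $\int\hat U\to0$, and elliptic estimates away from $\supp f$.
\end{proof}

\section{Global approximation}\label{sec:global}

We use Corvino's deformation theorem \cite{Co} in the form given by Delay \cite[Theorem 1.1 and Section 2.2]{De}. A smooth metric $\hat g$ on a compact annulus $\overline{\mathcal A}$ is \emph{static} if
\begin{equation}\label{eq:static}
\nabla^2N-(\Delta N)\hat g-N\operatorname{Ric}=0
\end{equation}
has a solution $N\not\equiv0$ in $\mathcal A$. Suppose that $\hat g$ is not static. Let $\eta$ be a cutoff equal to $1$ near one boundary component and to $0$ near the other. If a smooth metric $\bar g$ is close enough to $\hat g$ in $C^\infty$, there is a smooth tensor $k$, vanishing to infinite order on $\partial\mathcal A$, such that
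\begin{equation}\label{eq:delay}
\Scal\bigl(\eta\hat g+(1-\eta)\bar g+k\bigr)=\eta\Scal_{\hat g}+(1-\eta)\Scal_{\bar g}.
\end{equation}
For each given $j$, one can take $k\to0$ in $C^j$ as $\bar g\to\hat g$.

\begin{theorem}\label{thm:approx}
Let $(M,g_0)$ be a smooth connected manifold without boundary, of dimension $n\ge7$. Let $w>0$ be smooth with $-L_{g_0}w>Kw^p$. Let $1<\beta<\alpha$, and assume that $\beta<2$ or that $g_0$ is locally conformally flat. Let $M_j$ be an exhaustion by compact smooth domains, with $M_0=\emptyset$, and with $M_1=M$ if $M$ is closed. Put $S_j=M_j\setminus\operatorname{int}M_{j-1}$, and let $\eps_j>0$.

Then there are a smooth metric $g$ and a smooth solution $u$ of \eqref{eq:Y} on $M$ such that, for each nonempty $S_j$,
\[
\|g-g_0\|_{\cC^\beta(S_j)}+\|u-w\|_{L^1(S_j)}<\eps_j,\qquad \inf_{S_j}(u-w)>-\eps_j,\qquad \sup_{S_j}u>1/\eps_j .
\]
\end{theorem}

\begin{proof}
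\emph{Step 1. Moving the source into flat balls.} We construct a smooth pair $(g_*,w_*)$ and a locally finite family of disjoint coordinate balls $B^l=B_{r_l}(x_l)$, at least one in each nonempty $S_j$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item On every $S_j$, $g_*$ is as close as we wish to $g_0$ in $\cC^\beta$, and $w_*$ is as close as we wish to $w$ in $C^0$.
\item The function $f_*=-L_{g_*}w_*-Kw_*^p$ is nonnegative. It is supported in $\bigcup_lB_{r_l/8}(x_l)$, and is not identically zero in any of these balls.
\item On $B_{r_l/2}(x_l)$, the metric $g_*$ is conformal to $\delta$ outside a compact subset of $\{r_l/4<|x-x_l|<r_l/2\}$, and $W_{g_*}\not\equiv0$.
\item The operator $-L_{g_*}-pKw_*^{p-1}$ is positive definite on $H_0^1(B^l)$.
\end{enumerate}

Suppose first that $M$ is not closed. We treat the shells in turn. Assume that the current pair $(g',w')$ has the required form on $M_{j-1}$. Assume also that outside $M_{j-1}$ we have $g'=g_0$ and the source $f'=-L_{g'}w'-Kw'^p$ is positive.

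Choose a smooth compact domain $T$ with $M_{j+1}\subset T\subset M_{j+2}$ on which $-L_{g'}-pKw'^{p-1}$ has no Dirichlet kernel. This is possible because the eigenvalues decrease strictly as $T$ grows. For small $\rho$, choose finitely many disjoint closed coordinate balls of radius at most $\rho$ in $\operatorname{int}S_j$, covering all of $S_j$ except a set of volume $\rho$.

If $g_0$ is locally conformally flat, use conformally flat charts and leave the metric unchanged. Otherwise use normal coordinates at $x_l$, and replace $g_0$ by $\delta$ on $B_{r_l/2}(x_l)$, with a cutoff in $B^l$. This change is $O(\rho^{2-\beta})$ in $\cC^\beta$. In either case add a $C^\infty$-small perturbation that gives (c). Call the resulting metric $g''$.

Next replace $f'$ by a smooth source $f''$. On $S_j$ take $f''=f'\sum_l\theta_l$. Here the $\theta_l\ge0$ are uniformly bounded bump functions, supported in $B_{r_l/8}(x_l)$, with integral equal to the volume of $B^l$. Keep $f''=f'$ on $M_{j-1}$ and outside the $\rho$-neighborhood of $M_j$. In between, arrange that $0<f''\le f'$ outside $M_j$.

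As $\rho\to0$, the sources $f''$ are bounded and converge weakly to $f'$. They therefore converge in $W^{-1,q}(T)$. Also $g''\to g'$ in $C^1$, so $L_{g''}\to L_{g'}$ as operators from $W^{1,q}$ to $W^{-1,q}$, by \eqref{eq:weakR}. The implicit function theorem gives smooth solutions of
\[
-L_{g''}w''=Kw''^p+f''\ \text{ in }T,\qquad w''=w'\ \text{ on }\partial T .
\]
They converge to $w'$ uniformly on $T$, and smoothly away from $S_j$. Cut off $w''-w'$ in a fixed collar of $\partial T$. There $f'>0$, so the source stays positive when $\rho$ is small.

We choose $\rho$ so small that the corrections are summable, within the prescribed tolerances, in $C^0$ on each shell and in $C^\infty$ on compact sets. The limit satisfies (a)--(c). It also satisfies (d), because the balls are small and $w_*\le2w$.

If $M$ is closed, first multiply $w$ by a constant slightly less than $1$, chosen so that the linearized operator is invertible on $M$. Then carry out one step with $T=M$.

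\emph{Step 2. The gluing annuli are not static.} On $\mathcal A_l=\{r_l/6<|x-x_l|<r_l/2\}$, the metric $\hat g=w_*^{4/(n-2)}g_*$ has scalar curvature $4n(n-1)$. Suppose that $N\not\equiv0$ solves \eqref{eq:static} there. Then $\{N\ne0\}$ is dense, and $\hat g$ is real analytic on this set in suitable coordinates \cite[Section 2]{Co}.

The trace of \eqref{eq:static} is $\Delta_{\hat g}N+4nN=0$. By conformal covariance, (d) says that $-\Delta_{\hat g}-4n$ is positive definite on $H_0^1(\mathcal A_l)$. So no component of $\{N\ne0\}$ is relatively compact in $\mathcal A_l$. Each component therefore meets a neighborhood of $\partial\mathcal A_l$, where the Weyl tensor vanishes. By analyticity and density it vanishes on all of $\mathcal A_l$. This contradicts (c).

\emph{Step 3. Insertion of the bubbles.} On $B_{r_l/4}(x_l)$, pass to the flat gauge and apply Proposition~\ref{prop:ball} to $w_*$. Its hypotheses hold by (b), (c) and (d). Returning to the gauge of $g_*$, we obtain pairs $(g_\eps,u_\eps)$. On $\{r_l/6\le|x-x_l|\le r_l/4\}$ we have $g_\eps=g_*$, and $u_\eps\to w_*$ smoothly.

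Extend $u_\eps$ to a function $\tilde u_\eps$ by cutting off $u_\eps-w_*$ in $\{r_l/5<|x-x_l|<r_l/4\}$. On $\mathcal A_l$ put $\bar g=\tilde u_\eps^{4/(n-2)}g_*$. Choose $\eta$ equal to $0$ near the inner boundary and equal to $1$ for $|x-x_l|\ge r_l/5$. Then the right side of \eqref{eq:delay} is the constant $4n(n-1)$.

Let $\tilde g$ be the metric given by \eqref{eq:delay}. In $B^l$ define
\[
u=\tilde u_\eps,\qquad
g=\begin{cases}
g_\eps&\text{for }|x-x_l|\le r_l/6,\\
\tilde u_\eps^{-4/(n-2)}\tilde g&\text{on }\mathcal A_l,\\
g_*&\text{for }|x-x_l|\ge r_l/2 .
\end{cases}
\]
Outside the balls put $(g,u)=(g_*,w_*)$. This pair is smooth and solves \eqref{eq:Y}. On $\mathcal A_l$, the difference $g-g_*$ tends to $0$ in any prescribed $C^j$ norm.

The balls are disjoint, so $\eps$ can be chosen separately for each of them. The required estimates now follow from (a) and Proposition~\ref{prop:ball}.
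\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:failure}]
Apply Theorem~\ref{thm:approx} to $M=B_1\setminus\{0\}$ and $g_0=\delta$, with a dyadic exhaustion. Choose $\eps_j\le2^{-j^2}$ with $\eps_j\le\frac12\min_{S_j}w$. Then $g-\delta$ extends by zero to a $\cC^\beta$ tensor on $B_1$, and $u$ has the stated properties.

In this flat case, $g-\delta$ is a sum of two parts. The first comes from the perturbations in (c) and from \eqref{eq:delay}. It can be made as small as we like in $C^{\lceil\alpha\rceil+1}(S_j)$ for each $j$. The second is the sum of the perturbations from Proposition~\ref{prop:ball}. These have disjoint supports, and their $\cC^\alpha$ norms are at most $C(n)(\sup w_*)^{1/2}$. So $g\in\cC^\alpha(B_1)$ when $w$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
The inequality $\Scal_{g_0}>4n(n-1)$ says that $w=1$ is a strict supersolution. So approximability in the stated ranges follows from Theorem~\ref{thm:approx}.

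Conversely, suppose that $g_0$ is $\beta$-approximable for some $\beta$ outside the stated range. We may lower $\beta$ to the threshold value. In case (i) with $n\ge10$, this value is $2$, and we choose a coordinate ball on which $W_{g_0}$ has no zeros. In the remaining cases the threshold is $\alpha$ and $n\le29$, and we choose any small ball.

The $u_k$ are positive supersolutions that converge to $1$ in $L^1$. By the weak Harnack inequality they have a uniform positive lower bound on the ball. Theorem~\ref{thm:upper}, with $\Lambda=\emptyset$, bounds them above on a smaller ball. Hence $u_k\to1$ in $C^1$ near its center, and the constant $1$ solves \eqref{eq:Y} there for $g_0$. This contradicts $\Scal_{g_0}>4n(n-1)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AM} A. Ambrosetti and A. Malchiodi, \emph{A multiplicity result for the Yamabe problem on $S^n$}, J. Funct. Anal. 168 (1999).
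\bibitem{BM} M. Berti and A. Malchiodi, \emph{Non-compactness and multiplicity results for the Yamabe problem on $S^n$}, J. Funct. Anal. 180 (2001).
\bibitem{BE} G. Bianchi and H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991).
\bibitem{Br} S. Brendle, \emph{Blow-up phenomena for the Yamabe equation}, J. Amer. Math. Soc. 21 (2008).
\bibitem{BrM} S. Brendle and F. C. Marques, \emph{Blow-up phenomena for the Yamabe equation II}, J. Differential Geom. 81 (2009).
\bibitem{CGS} L. Caffarelli, B. Gidas and J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989).
\bibitem{CL} C.-C. Chen and C.-S. Lin, \emph{On the asymptotic symmetry of singular solutions of the scalar curvature equations}, Math. Ann. 313 (1999).
\bibitem{CM} D. Cioranescu and F. Murat, \emph{A strange term coming from nowhere}, in: Topics in the Mathematical Modelling of Composite Materials, Birkh\"auser, 1997.
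\bibitem{Co} J. Corvino, \emph{Scalar curvature deformation and a gluing construction for the Einstein constraint equations}, Comm. Math. Phys. 214 (2000).
\bibitem{De} E. Delay, \emph{Localized gluing of Riemannian metrics in interpolating their scalar curvature}, Differential Geom. Appl. 29 (2011); arXiv:1003.5146.
\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.
\bibitem{GL} L. Gong and Y. Y. Li, \emph{Conformal metrics of constant scalar curvature with unbounded volumes}, arXiv:2406.06898.
\bibitem{I} Z.-C. Han, Q. Jiang, H.-Y. Wang, J. Xiong and L. Zhang, \emph{Isolated singularities of solutions to the Yamabe equation in higher dimensions I}, arXiv:2609.28323.
\bibitem{II} Z.-C. Han, Q. Jiang, H.-Y. Wang, J. Xiong and L. Zhang, \emph{Isolated singularities of solutions to the Yamabe equation in higher dimensions II}, arXiv:2610.24703.
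\bibitem{HXZ} Z.-C. Han, J. Xiong and L. Zhang, \emph{Asymptotic behavior of solutions to the Yamabe equation with an asymptotically flat metric}, J. Funct. Anal. 285 (2023).
\bibitem{KMS} M. Khuri, F. C. Marques and R. Schoen, \emph{A compactness theorem for the Yamabe problem}, J. Differential Geom. 81 (2009).
\bibitem{KMPS} N. Korevaar, R. Mazzeo, F. Pacard and R. Schoen, \emph{Refined asymptotics for constant scalar curvature metrics with isolated singularities}, Invent. Math. 135 (1999).
\bibitem{LP} J. M. Lee and T. H. Parker, \emph{The Yamabe problem}, Bull. Amer. Math. Soc. 17 (1987).
\bibitem{Lo} J. Lohkamp, \emph{Curvature $h$-principles}, Ann. of Math. 142 (1995).
\bibitem{Ma} F. C. Marques, \emph{Isolated singularities of solutions to the Yamabe equation}, Calc. Var. Partial Differential Equations 32 (2008).
\bibitem{Ta} S. Taliaferro, \emph{Existence of large singular solutions of conformal scalar curvature equations in $S^n$}, J. Funct. Anal. 224 (2005).
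\bibitem{TZ} S. Taliaferro and L. Zhang, \emph{Asymptotic symmetries for conformal scalar curvature equations with singularity}, Calc. Var. Partial Differential Equations 26 (2006).
\bibitem{Wa} J. Wan, \emph{Scalar curvature flexibility in the Riemannian Burnett compactness class}, arXiv:2608.08707.
\bibitem{XZ} J. Xiong and L. Zhang, \emph{Isolated singularities of solutions to the Yamabe equation in dimension 6}, Int. Math. Res. Not. (2022).
\end{thebibliography}
\end{document}
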